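\documentclass[12pt]{amsart}

\usepackage[letterpaper,margin=.9in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\sfm{{\mathsf m}}
\def\sfu{{\mathsf u}}
\def\sfv{{\mathsf v}}
\def\sfw{{\mathsf w}}
\def\sfx{{\mathsf x}}
\def\sfC{{\mathsf C}}
\def\sfD{{\mathsf D}}
\def\bfz{{\mathbf z}}
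\def\Gr{{\mathsf{Gr}}}
\def\qgr{{\mathsf{qgr}}}
\def\wY{\widetilde{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sum}{sum}

\begin{document}

\title[Twists of elliptic algebras]{Twists and derived equivalences of elliptic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chirvasitu, Kanda, and Smith showed that adding an $n$-torsion point to $\tau$ replaces Feigin and Odesskii's algebra $Q_{n,k}(E,\tau)$ by a twist. We prove a converse that is valid for all $n$, $k$, $E$, and $\tau$, and that assumes only a derived equivalence. If the non-commutative projective spaces attached to two such algebras have equivalent derived categories, then each algebra is isomorphic to a twist of the other by an element of the Heisenberg group. The derived category is that of $\PP^{n-1}$ exactly when $k=n-1$ or $n\tau=0$. In all other cases it determines, and is determined by, the integer $n$, the residues $k^{\pm1}$ modulo $n$, and the pair $(E,n\tau)$. The equivalence itself need not come from a twist. The proofs use a definition of $Q_{n,k}(E,\tau)$ in terms of stable bundles.
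\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Notation and conventions}

Our notation is that of \cite{CKS1}. Thus $e(z)=e^{2\pi iz}$, $\Lambda=\ZZ+\ZZ\eta$ with $\operatorname{Im}\eta>0$, $E=\CC/\Lambda$, and $E[n]=\frac1n\Lambda/\Lambda$. The integers $n>k\ge1$ are coprime, and $k'\in\{1,\ldots,n-1\}$ is the inverse of $k$ modulo $n$. Isomorphisms of elliptic curves preserve the origin.

Modules are right modules. For a noetherian graded algebra $Q$, we denote by $\Gr(Q)$ the category of graded modules, by $\qgr(Q)$ the category of finitely generated graded modules modulo the finite dimensional ones, and by $\sfD(Q)$ the bounded derived category of $\qgr(Q)$. Functors are linear over the base field, and functors between derived categories are exact. We abbreviate $\dim\Hom$ and $\dim\Ext^j$ to $\hom$ and $\ext^j$.

\subsection{The algebras $Q_{n,k}(E,\tau)$ and their twists}
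\label{ssect.known}

Let $V$ have basis $\{x_i\mid i\in\ZZ_n\}$, and let $\theta_0,\ldots,\theta_{n-1}$ be the theta functions in \cite[Prop.~2.6]{CKS1}. For $\tau\notin\frac1n\Lambda$, Feigin and Odesskii's algebra $Q_{n,k}(E,\tau)$ \cite{OF89} is the quotient of $TV$ by the relations
\begin{equation}\label{eq.relns}
\sum_{r\in\ZZ_n}\frac{\theta_{j-i+(k-1)r}(0)}{\theta_{j-i-r}(-\tau)\theta_{kr}(\tau)}\,x_{j-r}x_{i+r},\qquad i,j\in\ZZ_n.
\end{equation}
The definition is extended to every $\tau\in E$ in \cite[Defn.~3.11]{CKS1}. The Heisenberg group $H_n$, generated by $S:x_i\mapsto e(\frac in)x_i$ and $T:x_i\mapsto x_{i+1}$, acts on $Q=Q_{n,k}(E,\tau)$ by automorphisms. The \textsf{twist} $Q^\sigma$ by a graded automorphism $\sigma$ is obtained by applying $1\otimes\sigma$ to the relations. It has the same category of graded modules as $Q$.

Chirvasitu, Kanda, and Smith established the following coincidences among these algebras.
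\begin{enumerate}
\item[(I)] If $\zeta\in E[n]$, then $Q_{n,k}(E,\tau+\zeta)=Q_{n,k}(E,\tau)^\sigma$ for some $\sigma\in H_n$ \cite[Thm.~4.3]{CKS1}.
\item[(II)] $Q_{n,k}(E,0)=Q_{n,n-1}(E,\tau)=\CC[x_0,\ldots,x_{n-1}]$ \cite[Props.~5.1 and 5.5]{CKS1}.
\item[(III)] $Q_{n,k}(E,\tau)\cong Q_{n,k'}(E,\tau)$ \cite[Prop.~3.21]{CKS1}, and isomorphic pairs $(E,\tau)$ give isomorphic algebras \cite[Thm.~1.2]{CKS5}.
\end{enumerate}

\subsection{The main result}

We show that this list is complete, even if the algebras are compared only through their derived categories. Call $Q_{n,k}(E,\tau)$ \textsf{degenerate} if $k=n-1$ or $\tau\in E[n]$. All the algebras are noetherian (Proposition~\ref{prop.regular}), so the next statement makes sense.

\begin{theorem}\label{thm.main}
Let $Q=Q_{n,k}(E,\tau)$ and $Q^\dagger=Q_{n^\dagger,k^\dagger}(E^\dagger,\tau^\dagger)$, with arbitrary parameters. The following are equivalent:
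\begin{enumerate}
\item $Q^\dagger\cong Q^\sigma$ as graded algebras for some $\sigma\in H_n$;
\item $\Gr(Q)\equiv\Gr(Q^\dagger)$;
\item $\qgr(Q)\equiv\qgr(Q^\dagger)$;
\item $\sfD(Q)\equiv\sfD(Q^\dagger)$;
\item $n=n^\dagger$, and either both algebras are degenerate, or $k^\dagger\in\{k,k'\}$ and there is an isomorphism $\mu:E\to E^\dagger$ such that $\mu(n\tau)=n\tau^\dagger$.
\end{enumerate}
\end{theorem}

In particular, (I) and (II) have the following converses.

\begin{corollary}
If $k\ne n-1$, then $\sfD(Q_{n,k}(E,\tau))\equiv\sfD(Q_{n,k}(E,\tau^\dagger))$ if and only if $\tau^\dagger\in\Aut(E)\tau+E[n]$. The category $\sfD(Q_{n,k}(E,\tau))$ is equivalent to $\sfD^b(\PP^{n-1})$ if and only if $k=n-1$ or $\tau\in E[n]$.
\end{corollary}

By analogy with Bondal and Orlov's results on Fano varieties \cite{BO}, one might hope that every equivalence in (4) is a shift of one as in (3). We show in \S\ref{ssect.spherical} that this is false for every non-degenerate $Q_{4,1}(E,\tau)$. We do not determine the group of autoequivalences of $\sfD(Q)$.

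\subsection{Earlier work}

For $n=3$ the theorem is essentially known; see \cite[Appendix~A]{AOU} and \cite{IM}. Mizuno's preprint \cite{Miz} states the implication $(4)\Rightarrow(3)$ for noetherian Artin-Schelter regular algebras. That statement does not recover the graded module category or the parameters, and we do not use it.

Tate and Van den Bergh \cite{TvdB} proved that $Q_{n,1}(E,\tau)$ is noetherian and regular. For general $k$, \cite{CKS4} gives the Hilbert series and the Koszul property when $\tau$ is not a torsion point, and regularity for all but countably many $\tau$. We use the first of these results. Since we need all these properties for every $\tau$, and in positive characteristic too, we derive them along the way.

Several of our tools have antecedents. Feigin and Odesskii \cite{FO98} related the classical limit of $Q_{n,k}(E,\tau)$ to extensions of stable bundles. Polishchuk \cite{Pol02} realized elliptic $R$-matrices as triple Massey products, and Hua and Polishchuk \cite{HuP} did the same for the Poisson bracket; the definition in \S\ref{ssect.frames} rests on that idea. Constructions relating different elliptic algebras appear in \cite{OF93}, and central elements at points of finite order in \cite{OF95}. The variety $Y$ in Section~\ref{sect.points} is a version of the characteristic variety of \cite{OF89,CKS2}. The fans in Proposition~\ref{prop.largest} are those of the M-resolutions of \cite{BC}, which Lekili and Tevelev \cite{LT} have linked to endomorphism algebras of bundles on curves of genus one. Reduction to finite fields was used for similar algebras in \cite{ATV1,TvdB}.

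\subsection{The contents of this paper}

In Section~\ref{sect.defn} we describe $Q_{n,k}(E,\tau)$, for $\tau\notin E[n]$, in terms of stable bundles. The description makes sense in every characteristic; one of this kind is asked for in \cite[\S3.2.5]{CKS1}. Section~\ref{sect.sub} compares the algebra with two smaller ones, on $n-k$ and $k$ generators, which allows us to argue by induction on $n$.

Section~\ref{sect.points} concerns point modules. They form a unique family $Y$ of maximal dimension. The polarized variety $Y$ determines $E$ and $\{k,k'\}$, and the extensions between its points determine $n\tau$.

The main difficulty is to show that a derived equivalence respects $Y$. In Section~\ref{sect.center} we show that after reduction modulo a prime there are central elements that cut out a finite set of points of $Y$ and nothing else. In Section~\ref{sect.derived} we complete a tilting complex along such a set, deduce that general points go to points, and prove Theorem~\ref{thm.main}.

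\section{A geometric definition of $Q_{n,k}(E,\tau)$}
\label{sect.defn}

Let $X$ be an elliptic curve over an algebraically closed field $\Bbbk$. We fix a trivialization of its canonical bundle and a \emph{non-zero} point $q\in X$.

\subsection{Stable objects}
\label{ssect.stable}

The \textsf{class} of $F\in\sfD^b(X)$ is $[F]=(\rank F,\deg F)$, and $\delta(F)\in X$ is the sum of a divisor of $\det F$. The Euler form is $\chi((r,d),(r',d'))=rd'-dr'$. A \textsf{stable object} is a shift of a stable bundle or of a skyscraper sheaf $\cO_p$. We use the following standard facts; see \cite{At}, \cite[Ch.~14]{Pol03}, and \cite{ST}.
\begin{enumerate}
\item A bundle with only scalar endomorphisms is stable. The classes of stable objects are the primitive vectors. Up to even shifts, those of a given class are parametrized by $\delta\in X$, and there is a universal family.
\item If $G$ and $G'$ are stable and are not shifts of one another, then $\RHom(G,G')$ lies in a single degree and has dimension $|\chi(G,G')|$. If $\chi(G,G')=1$, the cone of a non-zero map $G\to G'$ is stable.
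\item Every bundle is a direct sum of bundles $G^{[\ell]}$, where $G^{[\ell]}$ is the indecomposable $\ell$-fold self-extension of a stable bundle $G$. One has $\hom(G^{[\ell]},G^{[m]})=\min(\ell,m)$.
\item The group generated by $[2]$ and the spherical twists in $\cO_X$ and $\cO_0$ acts on classes through all of $\operatorname{SL}_2(\ZZ)$. It preserves stability, and it preserves $\delta(G)-\delta(G')$ when $[G]=[G']$.
\end{enumerate}

\subsection{Frames and their algebras}
\label{ssect.frames}

We work with $\ZZ$-algebras $A=\bigoplus_{i\le j}A_{ij}$, with products $A_{ij}A_{jl}\subseteq A_{il}$ and local units $e_i\in A_{ii}$. A graded algebra $Q$ gives the $\ZZ$-algebra $A_{ij}=Q_{j-i}$, whose modules are the graded $Q$-modules.

\begin{definition}
A \textsf{frame} $(L,\xi)$ consists of stable objects $L_i$ and $\xi_i$, $i\in\ZZ$, whose classes $[L]$ and $[\xi]$ do not depend on $i$, such that every $\RHom(L_i,\xi_j)$ is non-zero and lies in degree zero, and
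$$
\delta(L_{i+1})\;=\;\delta(L_i)-q,\qquad \delta(\xi_{i+1})\;=\;\delta(\xi_i)+q.
$$
Its \textsf{dimension} is $n=\chi([L],[\xi])$. We set $V_i:=\Hom(L_i,\xi_i)$ and $W_i:=\Hom(L_i,\xi_{i+1})$.
\end{definition}

Our constructions will be invariant under the group in \S\ref{ssect.stable}(4). We can therefore always put a frame in \textsf{normal form}: the $L_i$ are line bundles of degree zero, and the $\xi_i$ are stable bundles of degree $n$ and rank $k$ with $1\le k\le n$. We call $(n,k)$ the \textsf{type} of the frame. Note that $k<n$ unless $n=1$.

A \textsf{representation} $P$ consists of finite dimensional spaces $P_i$ and linear maps $P_{i-1}\otimes V_i\to P_i$. By Serre duality, such a map amounts to a morphism $\phi_i$ as in the triangle
\begin{equation}\label{eq.triangle}
P_i\otimes L_i\;\xrightarrow{\ \iota\ }\;F_i(P)\;\xrightarrow{\ \pi\ }\;P_{i-1}\otimes\xi_i\;\xrightarrow{\ \phi_i\ }\;P_i\otimes L_i[1].
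\end{equation}
Thus $mv=0$ if and only if $m\otimes v:L_i\to P_{i-1}\otimes\xi_i$ lifts to $F_i=F_i(P)$. In normal form, \eqref{eq.triangle} is a short exact sequence of bundles, and $F_i$ is an exact functor of $P$.

Since $q\ne0$, there are no morphisms of any degree between $L_i$ and $L_{i+1}$, or between $\xi_i$ and $\xi_{i+1}$. It follows that $f\mapsto\pi f\iota$ is injective on $\Hom(F_i,F_{i+1})$.

\begin{definition}
A representation $P$ is a \textsf{module} if, for every $i$ and every $w\in W_i$, there is a morphism $w_P:F_i(P)\to F_{i+1}(P)$ such that $\pi w_P\iota=1\otimes w$.
\end{definition}

The morphism $w_P$ is unique, and hence natural in $P$. If $P_{i-1}$, $P_i$, and $P_{i+1}$ have dimension one, the $i^{\rm th}$ condition says that
\begin{equation}\label{eq.thin}
\hom(F_i,F_{i+1})\;=\;n,
\end{equation}
and then $w\mapsto w_P$ identifies $W_i$ with $\Hom(F_i,F_{i+1})$.

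In general the condition is quadratic. Indeed, $1\otimes w$ extends uniquely to $\tilde w:F_i\to P_i\otimes\xi_{i+1}$, and the obstruction to lifting $\tilde w$ to $F_{i+1}$ is the Massey product
$$
\phi_{i+1}\tilde w\;\in\;\Ext^1(F_i,P_{i+1}\otimes L_{i+1})\;=\;\Hom(L_{i+1},\xi_i)^*\otimes\Hom(P_{i-1},P_{i+1}).
$$
This is natural in $P$, so its value on $w'\in\Hom(L_{i+1},\xi_i)$ is the action of an element $\sfm_i(w,w')\in V_i\otimes V_{i+1}$ that does not depend on $P$. Let $A(L,\xi)$ be the $\ZZ$-algebra generated by $A_{i-1,i}=V_i$ with the relations $\sfm_i(w,w')$. The modules just defined are the $A(L,\xi)$-modules with finite dimensional components. Rescaling any $V_i$ preserves the relations, so we will not keep track of non-zero scalars when comparing such algebras.

\subsubsection{Frames of dimension one}
\label{sssect.one}
If $n=1$, let $M$ be the representation with all $M_i=\Bbbk$ and all $\phi_i\ne0$. The $F_i(M)$ are stable, with the same class and the same $\delta$, so \eqref{eq.thin} holds. Hence there are no relations: $\dim A_{ij}=1$ and $e_iA\cong M_{\ge i}$.

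\subsubsection{Duality}
\label{sssect.dual}
The objects $(\xi_{-i}^\vee,L_{-i}^\vee)$ form a frame for the point $-q$. Dualizing \eqref{eq.triangle} shows that $(P_i)$ is a module for $(L,\xi)$ if and only if $(P_{-i-1}^*)$ is a module for the dual frame. The two algebras are therefore opposite to each other, up to reindexing.

\subsection{Comparison with the definition by theta functions}

Let $t_q$ be translation by $q$. Let $\cU$ be a stable bundle of rank $n$ and degree $-k$, and let $\cN$ be a line bundle of degree zero such that $\Phi:=\cN\otimes t_{q*}(-)$ satisfies $\delta(\Phi\cU)=\delta(\cU)+q$. Then $L_i=\Phi^i\cO_0[-1]$ and $\xi_i=\Phi^i\cU$ form a frame. Applying $(r,d)\mapsto(-d,r)$ to the classes shows that its type is $(n,k)$. Since $\Phi$ identifies each $V_i$ with $V_{i+1}$, the $\ZZ$-algebra comes from a graded algebra, which we denote by $Q(X,q,\cU,\cN)$.

Its relations are easy to compute. Put $p_i=iq$. The spaces $V_i$, $W_i$, and $\Hom(L_{i+1},\xi_i)$ are the fibers $\xi_i|_{p_i}$, $\xi_{i+1}|_{p_i}$, and $\xi_i|_{p_{i+1}}$. For a non-zero $\phi_i\in V_i^*$, the object $F_i$ is the kernel of $\phi_i:\xi_i\to\cO_{p_i}$. The map $\tilde w$ is the unique rational map $s:\xi_i\dashrightarrow\xi_{i+1}$ whose only pole is a simple pole at $p_i$ with residue $\phi_i(-)w$. Hence, up to a non-zero constant,
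\begin{equation}\label{eq.residue}
(\phi_i\otimes\phi_{i+1})\big(\sfm_i(w,w')\big)\;=\;\phi_{i+1}\big(s(p_{i+1})w'\big)
\end{equation}
(cf.\ \cite[Thm.~4]{Pol02}).

\begin{proposition}\label{prop.compare}
Assume $\tau\notin\frac1n\Lambda$. Let $X=\CC/\frac1n\Lambda$ and let $q$ be the image of $\tau$, so that $(X,q)\cong(E,n\tau)$. There are $\cU$ and $\cN$ as above such that $Q_{n,k}(E,\tau)\cong Q(X,q,\cU,\cN)$.
\end{proposition}
\begin{proof}
Let $\xi_j$ be the bundle whose local sections are the $V$-valued functions satisfying
$$
f(z+\tfrac1n)\;=\;S^{-k}f(z),\qquad f(z+\tfrac1n\eta)\;=\;e(kz+j\tau)\,T^{-1}f(z).
$$
These conditions are compatible because $ST=e(\frac1n)TS$. The endomorphism bundle of $\xi_j$ is the sum of the flat line bundles spanned by the $S^aT^b$, and only one of these is trivial. Hence $\xi_j$ is stable. In the coordinate $u=nz$, the multipliers of $\det\xi_j$ are $\pm1$ and $\pm e(ku+jn\tau)$, so $\deg\xi_j=-k$ and $\delta(\xi_{j+1})=\delta(\xi_j)+q$. Take $\cU=\xi_0$, and let $\cN$ have multipliers $1$ and $e((k+1)\tau)$. Then $\Phi\xi_j=\xi_{j+1}$, and all the $V_j$ are identified with $V$.

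Define an operator $\rho(z)$ on $V\otimes V$ by
$$
\rho(z)(x_i\otimes x_j)\;:=\;\sum_{r\in\ZZ_n}\frac{\theta_{j-i+(k-1)r}(\tau-z)}{\theta_{j-i-r}(-z)\theta_{kr}(\tau)}\,x_{j-r}\otimes x_{i+r}.
$$
By \cite[Prop.~2.6]{CKS1}, its poles are simple and lie in $\frac1n\Lambda$, its residue at $0$ is a non-zero scalar, and
\begin{align*}
\rho(z+\tfrac1n)&\;=\;(1\otimes S^{-k})\,\rho(z)\,(S^k\otimes1),\\
\rho(z+\tfrac1n\eta)&\;=\;e(\tau)\,(1\otimes T^{-1})\,\rho(z)\,(T\otimes1).
\end{align*}
Up to a non-zero constant, the map $s$ in \eqref{eq.residue} is therefore $s(z)v=(\phi_i\otimes1)\rho(z-i\tau)(v\otimes w)$. So $\sfm_i(w,w')$ is a fixed non-zero multiple of $\rho(\tau)(w'\otimes w)$, and these elements span the same space as \eqref{eq.relns}.
\end{proof}

\section{Subframes and quotient frames}
\label{sect.sub}

\subsection{Two smaller algebras}

Let $(L,\xi)$ be a frame of dimension $n\ge2$. A \textsf{subframe} is a frame $(L',\xi)$ of smaller dimension with $\chi([L],[L'])=1$. A \textsf{quotient frame} is a frame $(L'',\xi)$ of smaller dimension with $\chi([L''],[L])=1$. We denote the three algebras by $A$, $A'$, and $A''$. In normal form the possibilities are
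$$
L_i'\;=\;L_i(p)\qquad\text{and}\qquad L''_i\;=\;\cO_{p_i}[-1],\quad p_i=p_0+iq,
$$
with $p,p_0\in X$ arbitrary. The dimensions are $n-k$ and $k$.

The non-zero maps $L_i\to L_i'$ and $L_i''\to L_i$ are unique up to scalars. They give an inclusion $V_i'\subseteq V_i$ and a surjection $V_i\to V_i''$. The cone $G=L_i(p_i)$ of $L_i''\to L_i$ does not depend on $i$, and it can be any line bundle of degree one. We call it the \textsf{cone} of the quotient frame. We write $\kappa_i:L_i\to G$ for the natural map, and
$$
K_i\;:=\;\ker(V_i\to V_i'')\;=\;\Hom(G,\xi_i)\kappa_i.
$$
Let $(K)$ be the ideal in $A$ generated by all the $K_i$.

\begin{lemma}\label{lem.sub}\leavevmode
\begin{enumerate}
\item The inclusions $V_i'\subseteq V_i$ extend to a homomorphism $A'\to A$.
\item $V_iK_{i+1}\subseteq K_iV_{i+1}$ in $A$. Consequently $e_{i-1}(K)=K_iA$.
\item $A/(K)$ is a quotient of $A''$.
\end{enumerate}
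\end{lemma}
\begin{proof}
We use the normal form.

(1) It suffices to show that every $A$-module $P$ restricts to an $A'$-module. The bundle $F_i'$ attached to the restriction is the pushout of $F_i$ along $L_i\to L_i(p)$. It consists of the sections of $F_i(p)$ whose residue lies in $(P_i\otimes L_i)|_p$. An element $w\in W_i'\subseteq W_i$ vanishes at $p$, so $w_P$ sends $(P_i\otimes L_i)|_p$ into the kernel of $\pi|_p$, which is $(P_{i+1}\otimes L_{i+1})|_p$. Hence $w_P$ extends to the required map $F_i'\to F_{i+1}'$.

(2) Let $P=e_{i-1}A/K_iA$. We must show that $P_iK_{i+1}=0$. Since $P_{i-1}K_i=0$, the pushout of \eqref{eq.triangle} along $\kappa_i$ splits, so there is a map
\begin{equation}\label{eq.rho}
\rho_i:F_i\to P_i\otimes G\qquad\text{such that}\qquad\rho_i\iota=1\otimes\kappa_i.
\end{equation}
The fiber of $\rho_i$ at $p_i$ is surjective. Otherwise $\lambda\rho_i$ would factor through $\kappa_i$ for some non-zero $\lambda\in P_i^*$, which would force $\lambda\phi_i=0$, whereas $P_i=P_{i-1}V_i$. This fiber map factors through $\xi_i|_{p_i}$ because $\kappa_i$ vanishes at $p_i$. Moreover, $\Hom(L_{i+1},F_i)=\Hom(L_{i+1},\xi_i)$ maps onto $\xi_i|_{p_i}$ because $\xi_i$ has slope $>1$. Finally, $\Hom(L_{i+1},G)$ is spanned by $\kappa_{i+1}$, which does not vanish at $p_i$. Hence, for each $m\in P_i$, there is $s:L_{i+1}\to F_i$ with $\rho_is=m\otimes\kappa_{i+1}$.

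Let $f\in\Hom(G,\xi_{i+1})$ and put $w=f\kappa_i$. Then $\pi w_P=(1\otimes f)\rho_i$, as both sides extend $1\otimes w$. So $w_Ps$ is a lift of $m\otimes f\kappa_{i+1}$ to $F_{i+1}$. Therefore $m\cdot f\kappa_{i+1}=0$.

(3) Let $P$ be an $A/(K)$-module, and choose $\rho_i$ as in \eqref{eq.rho} for every $i$. Restriction along $\iota$ embeds $\Hom(F_i,G)$ in $P_i^*$, so every map $F_i\to G$ factors through $\rho_i$. Thus each $w_P$ extends to a map $C_i\to C_{i+1}$, where $C_i$ is the complex $[F_i\xrightarrow{\rho_i}P_i\otimes G]$ in degrees $0$ and $1$. Since $L_i''\cong[L_i\to G]$, there is an exact sequence of complexes
$$
0\to P_i\otimes L_i''\to C_i\to P_{i-1}\otimes\xi_i\to0.
$$
Projection to the terms of degree zero maps it to \eqref{eq.triangle}. It is therefore the triangle attached to the action of $V_i''$ on $P$, and the map $C_i\to C_{i+1}$ lifts the image of $w$ in $W_i''$. As $W_i\to W_i''$ is surjective, $P$ is an $A''$-module.
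\end{proof}

\subsection{Hilbert series}

Call a frame of dimension $n$ \textsf{flat} if $\dim A_{i,i+d}=\binom{n+d-1}{d}$ for all $i$ and all $d\ge0$.

\begin{proposition}\label{prop.flat}
For every frame, $\dim A_{i,i+d}\le\binom{n+d-1}{d}$. If the frame is flat and $n\ge 2$, then
\begin{enumerate}
\item all its subframes and quotient frames are flat, and $A/(K)=A''$;
\item $A$ is a projective left $A'$-module, and $A'_{jl}A/A'_{j,l+1}A\cong A'_{jl}\otimes e_lA''$, where $A''$ is given by the quotient frame with cone $L'_{l+1}$;
\item an $A''$-module with a linear resolution has a linear resolution over $A$;
\item $A$ is Koszul of global dimension $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $n$, starting from \S\ref{sssect.one}. Fix a subframe, and let $B_{lm}$ be a complement to $V'_{l+1}A_{l+1,m}$ in $A_{lm}$, with $B_{ll}=A_{ll}$. By induction on $m-j$, multiplication gives a surjection
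\begin{equation}\label{eq.pbw}
\bigoplus_{j\le l\le m}A'_{jl}\otimes B_{lm}\;\longrightarrow\;A_{jm}.
\end{equation}
For the quotient frame with cone $L'_{l+1}$ we have $K_{l+1}=V'_{l+1}$, so $\dim B_{lm}\le\dim A''_{lm}$ by Lemma~\ref{lem.sub}. The inequality now follows from $(1-t)^{-(n-k)}(1-t)^{-k}=(1-t)^{-n}$.

If the frame is flat, then \eqref{eq.pbw} is bijective and every inequality just used is an equality. For a given $l$, every quotient frame arises from some subframe. This proves (1) and (2). Applying $-\otimes_{A'}A$ to the linear resolution of the simple $A'$-module in degree $l$ gives a linear resolution of $e_lA''$ over $A$. The change of rings spectral sequence for $\Tor$ then gives (3). Statement (4) follows from (3), applied to the simple modules, and from the Hilbert series.
\end{proof}

By \S\ref{sssect.dual} there is a dual statement. If $(L,\xi)$ is flat, and $(L,\xi'')$ is a frame of smaller dimension with $\chi([\xi],[\xi''])=1$, then $(L,\xi'')$ is flat and the maps $\xi_i\to\xi_i''$ induce a surjection
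\begin{equation}\label{eq.dual.quot}
A(L,\xi)\;\longrightarrow\;A(L,\xi'').
\end{equation}

\begin{corollary}\label{cor.flat}
The frame in Proposition~\ref{prop.compare} is flat.
\end{corollary}
\begin{proof}
By \cite[Thm.~1.1]{CKS4}, $Q_{n,k}(E,\tau)$ has Hilbert series $(1-t)^{-n}$ when $\tau$ is not a torsion point. Such points are dense, and $\dim Q_{n,k}(E,\tau)_d$ is upper semicontinuous on $\CC-\frac1n\Lambda$. This gives the inequality opposite to that in Proposition~\ref{prop.flat}.
\end{proof}

\section{Point modules}
\label{sect.points}

In this section $(L,\xi)$ is a flat frame of type $(n,k)$, $n\ge2$, in normal form.

\subsection{The modules $M_y$}
\label{ssect.My}

Write $\frac nk=n_1-1/(n_2-\cdots-1/n_g)$ with all $n_a\ge2$. Reversing the sequence $(n_1,\ldots,n_g)$ replaces $k$ by $k'$, and all the $n_a$ equal $2$ exactly when $k=n-1$. Define
$$
\sfv_0=(1,0),\qquad\sfv_1=(0,-1),\qquad\sfv_{a+1}=n_a\sfv_a-\sfv_{a-1},\qquad\sfw_a=\sfv_a-\sfv_{a+1}.
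$$
Then $\chi(\sfv_{a+1},\sfv_a)=1$ and $\sfv_{g+1}=-[\xi]$. The numbers $\chi(\sfv_a,[\xi])$, $0\le a\le g$, decrease strictly from $n$ to $1$, and $\chi(\sfv_b,\sfv_a)$ increases strictly with $b\ge a$. Also
$$
\sfw_{a-1}-\sfw_a\;=\;(n_a-2)\sfv_a\qquad\text{and}\qquad\chi(\sfw_{a-1},\sfw_a)\;=\;n_a-2.
$$
Let $\sfC$ be the real cone spanned by $[L]$ and $-[\xi]$. The path $\sfv_0,\ldots,\sfv_{g+1}$ is the compact part of the boundary of the convex hull of the non-zero lattice points in $\sfC$. Define
$$
\wY\;:=\;\{y\in X^{g+1}\mid y_0+\cdots+y_g=\delta(L_0)+\delta(\xi_0)\}.
$$
The functions $b_a=y_0+\cdots+y_{a-1}$, $1\le a\le g$, identify $\wY$ with $X^g$.

Fix $y\in\wY$. Starting from $L^{(0)}=L$, there are successive quotient frames $(L^{(a)},\xi)$, $a\le g$, with $[L^{(a)}]=\sfv_a$ and $\delta(L_i^{(a)})=\delta(L_i)-b_a$. They give surjections
$$
A\;=\;A^{(0)}(y)\;\to\;A^{(1)}(y)\;\to\;\cdots\;\to\;A^{(g)}(y).
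$$
The last frame has dimension one. We write $M_y$ for its module $M$ in \S\ref{sssect.one}, viewed as an $A$-module. If we put $L_i^{(g+1)}=\xi_i[-1]$, the class $\phi_i(y)$ of $M_y$ is given by the composition
$$
L_i^{(g+1)}\;\to\;L_i^{(g)}\;\to\;\cdots\;\to\;L_i^{(0)}.
$$
The cone $G_a=G_a(y)$ of $L_i^{(a+1)}\to L_i^{(a)}$ is stable, with class $\sfw_a$ and $\delta(G_a)=y_a$. It is a bundle, because $\chi([L],\sfw_a)$ and $\chi(\sfw_a,[\xi])$ are positive and $\Hom(G_a,\xi_i)\ne0$.

\begin{lemma}\label{lem.My}\leavevmode
\begin{enumerate}
\item Each $(M_y)_{\ge i}$ has a linear resolution.
\item If the $G_a$ are pairwise non-isomorphic, then $F_i(M_y)\cong G_0\oplus\cdots\oplus G_g$.
\item The pullback of $\cO(1)$ along the morphism $\phi_i:\wY\to\PP(V_i^*)$ is numerically equivalent to the ample divisor
$$
H\;:=\;\sum_{a=0}^g\{y_a=0\}\,+\,\sum_{a=1}^g(n_a-2)\{b_a=0\}.
$$
\end{enumerate}
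\end{lemma}
\begin{proof}
(1) Since $(M_y)_{\ge i}=e_iA^{(g)}(y)$, this follows from Proposition~\ref{prop.flat}(3).

(2) By the octahedral axiom, $F_i(M_y)$ is an iterated extension with $G_g$ at the bottom and $G_0$ at the top. The slope of $G_a$ is a non-decreasing function of $a$, so $\Ext^1(G_a,G_b)=0$ for $a<b$.

(3) Using universal families, the spaces $\Hom(L_i^{(a+1)},L_i^{(a)})$ form line bundles $\cH_a$ on $\wY$, and $\phi_i^*\cO(-1)=\cH_0\otimes\cdots\otimes\cH_g$. Fix $1\le a\le g$, and apply an autoequivalence taking $L_i^{(a)}$ to $\cO_p$, where $p+b_a$ is constant. It takes $L_i^{(a+1)}$ and $L_i^{(a-1)}[-1]$ to line bundles $\cE$ and $\cE'$ with $\deg\cE-\deg\cE'=\chi(\sfv_{a+1},\sfv_{a-1})=n_a$. The fibers of $\cH_a$ and $\cH_{a-1}$ become $\cE^{-1}|_p$ and $\cE'|_p$. So $\phi_i^*\cO(1)$ has degree $n_a$ on the $a^{\rm th}$ coordinate axis of $X^g$, as does $H$.

If $a<g$, then $\cE=\cE_0(p')$ with $\cE_0$ and $p'+b_{a+1}$ constant. Up to pullbacks from the factors of $X^g$, the bundle $\cH_a^{-1}$ is then given by the divisor $\{p=p'\}$, which is a translate of $\{y_a=0\}$. Hence $\phi_i^*\cO(1)$ and $H$ differ numerically by a sum of pullbacks from the factors. That sum has degree zero on each axis, so it is numerically trivial.
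\end{proof}

\subsection{The largest family of points}

For the rest of this section $\Bbbk=\CC$ and $n\ge3$. Let $\nabla:=\bigoplus_{0\le i\le j<n}A_{ij}$. A \textsf{point} is a $\nabla$-module whose $n$ components have dimension one and whose classes $\phi_1,\ldots,\phi_{n-1}$ are non-zero. The isomorphism classes of points form a closed subset
$$
\Gamma\;\subseteq\;\PP(V_1^*)\times\cdots\times\PP(V_{n-1}^*).
$$
Each $M_y$ gives a point by truncation. For a bundle $F$ and a stable bundle $G$, let $F^{<G}$ be the sum of the indecomposable summands of $F$ whose slope is less than that of $G$, and put
$$
h_F(G)\;:=\;\chi\big([L]-[F^{<G}],[G]\big).
$$

\begin{lemma}\label{lem.classify}
The bundles $F_1,\ldots,F_{n-1}$ attached to a point are isomorphic to a single bundle $F$, which determines the point. There are a finite set of pairwise non-isomorphic stable bundles $G$ and integers $\ell(G)\ge1$ such that
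\begin{equation}\label{eq.shape}
F\;\cong\;\bigoplus_G\big(G^{[\ell(G)]}\big)^{\oplus h_F(G)}.
\end{equation}
\end{lemma}
\begin{proof}
We compare $F_1$ and $F_2$; the other consecutive pairs are treated in the same way. A non-zero map from $F_i$ to a line bundle of degree zero, or to $F_i$ from a stable bundle of slope $\frac nk$, would split \eqref{eq.triangle}. So the summands of $F_i$ have slopes in the open interval $(0,\frac nk)$. In other words, their classes have positive coordinates in the basis $[L],[\xi]$.

Let $G$ be stable with slope in this interval. Then $[L]-[F_i^{<G}]$ is a non-zero element of $\sfC$, so $h_{F_i}(G)>0$. The restriction map $\Hom(F_i,G^{[\ell]})\to\Hom(L_i,G^{[\ell]})$ is injective. If $G^{[\lambda_1]},\ldots,G^{[\lambda_r]}$ are the summands of $F_i$ built from $G$, this says that
\begin{equation}\label{eq.ineq}
\min(\lambda_1,\ell)+\cdots+\min(\lambda_r,\ell)\;\le\;\ell\,h_{F_i}(G).
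\end{equation}
In particular $r\le h_{F_i}(G)$.

Let $\{i,j\}=\{1,2\}$. By \eqref{eq.thin}, Serre duality, and the equality $\chi(F_1,F_2)=0$, we have $\hom(F_i,F_j)=n=\hom(L_i,F_j)$. Hence \eqref{eq.ineq} is an equality whenever $G^{[\ell]}$ is a summand of $F_j$. In that case $r=h_{F_i}(G)$, and $\lambda_1,\ldots,\lambda_r$ are all $\ge\ell$. By symmetry, $F_1$ and $F_2$ both have the form \eqref{eq.shape}, with the same $G$'s and the same $\ell(G)$'s. Induction on the slope gives $h_{F_1}(G)=h_{F_2}(G)$, so $F_1\cong F_2$.

Now $\dim\End(F)=n$. The map $\End(F)\to\Hom(L_i,F)$, $f\mapsto f\iota$, is injective and hence bijective. Any two choices of $\iota$ thus differ by an automorphism of $F$, so $F$ determines $\phi_i$ up to a scalar.
\end{proof}

Let $\Sigma$ be the group of permutations of $\{0,\ldots,g\}$ that preserve the function $a\mapsto\sfw_a$. Let $Y:=\wY/\Sigma$, and let $Y^\circ\subseteq Y$ be the open set where the $G_a$ are pairwise non-isomorphic. By Lemmas~\ref{lem.My} and~\ref{lem.classify}, the $\phi_i$ induce a morphism $Y\to\Gamma$ that is injective on $Y^\circ$. We use the symbols $M_y$ and $H$ on $Y$ as well as on $\wY$.

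\begin{proposition}\label{prop.largest}
The complement in $\Gamma$ of the image of $Y^\circ$ has dimension $<g=\dim Y$.
\end{proposition}
\begin{proof}
There are finitely many possibilities for the classes and integers in \eqref{eq.shape}. Fix one, and let $t$ be the number of $G$'s. Since $\delta(F)$ is fixed and $F$ determines the point, the corresponding constructible subset of $\Gamma$ has dimension $\le t-1$. We will show that $t\le g+1$, and that equality holds only for points in the image of $Y^\circ$.

List the classes of the $G$'s as $\sfx_1,\ldots,\sfx_r$ in order of non-decreasing slope, repeating each $\ell(G)$ times. Thus $r\ge t$. Let $h_1,\ldots,h_r$ be the corresponding numbers $h_F(G)$. Put $\sfu_0=[L]$ and $\sfu_j=\sfu_{j-1}-h_j\sfx_j$. Then $\sfu_r=-[\xi]$ and $h_j=\chi(\sfu_{j-1},\sfx_j)$. Each $\sfu_j$ is the image of $\sfu_{j-1}$ under a transvection, so it is primitive. The $\sfu_j$ subdivide $\sfC$. The $j^{\rm th}$ cone of the subdivision is spanned by a segment whose lattice length and height both equal $h_j$. It is therefore either unimodular or the cone of a Wahl singularity $\frac1{h^2}(1,ha-1)$.

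Complete the subdivisions of $\sfC$ given by the $\sfu_j$ and by the $\sfv_a$, using the same unimodular cones outside $\sfC$. This gives two projective toric surfaces, with canonical classes $K_\sfu$ and $K_\sfv$. Noether's formula $K^2+\chi_{\rm top}=12$ holds for rational surfaces with only Wahl singularities \cite[Prop.~2.6]{HaP}. Hence
$$
K_\sfu^2-K_\sfv^2\;=\;g+1-r.
$$
Let $\psi_\sfu$ and $\psi_\sfv$ be the homogeneous piecewise linear functions on $\sfC$ that equal $1$ on the two paths. The path of the $\sfu_j$ lies in the convex hull of the non-zero lattice points of $\sfC$, so $\psi_\sfv\ge\psi_\sfu$. On a common toric resolution, $K_\sfu-K_\sfv$ is therefore represented by the effective divisor $\Delta$ whose coefficients are the values of $\psi_\sfv-\psi_\sfu$ at the rays interior to $\sfC$. The inequalities $\chi(\sfx_j,\sfx_{j+1})\ge0$ say that $\{\psi_\sfu\ge1\}$ is convex, so $K_\sfu\cdot\Delta\ge0$. Thus
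$$
g+1-r\;=\;2K_\sfu\cdot\Delta-\Delta^2\;\ge\;-\Delta^2.
$$
Since $\Delta$ is contractible, $\Delta^2<0$ unless $\Delta=0$. Hence $t\le r\le g+1$. If $t=g+1$, then every $\ell(G)$ is $1$ and the two paths coincide. In that case $h_j=1$ and $\sfx_j=\sfw_{j-1}$, so $F\cong\bigoplus G_a(y)$ for some $y\in Y^\circ$.
\end{proof}

\subsection{Extensions between points}

Call $y\in\wY$ \textsf{separated} if $y_a-y_b\notin\{0,\pm q\}$ whenever $a\ne b$. Let $\epsilon_c\in\ZZ^{g+1}$ have entries $1$ and $-1$ in positions $c-1$ and $c$, and zeros elsewhere.

\begin{proposition}\label{prop.ext}
Suppose that $n_c\ge3$, that $0\ne t\in X$, and that $y$ and $y'=y+t\epsilon_c$ are separated. Then
$$
\Ext^1_\nabla(M_y,M_{y'})\oplus\Ext^1_\nabla(M_{y'},M_y)\;\ne\;0\quad\Longleftrightarrow\quad t=\pm q.
$$
\end{proposition}
\begin{proof}
($\Leftarrow$) By symmetry we may assume $t=-q$. The frame $(L^{(c-1)},L^{(c+1)}[1])$ is the same for $y$ and $y'$. It has dimension $n_c$, and its quotient frames have dimension one. By Proposition~\ref{prop.flat} and \eqref{eq.dual.quot}, it is flat and its algebra $B$ is a quotient of $A$. The modules $M_y$ and $M_{y'}$ come from its quotient frames with cones $G_{c-1}(y)$ and $G_{c-1}(y')$.

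Let $B'$ be the algebra of the subframe with $L_1'=G_{c-1}(y)$. Then $L_2'=G_{c-1}(y')$. The kernel of $e_0B\to(M_y)_{\ge0}$ is $\Omega=B'_{01}B$, and by Proposition~\ref{prop.flat}(2) it maps onto the sum of $n_c-1$ copies of $(M_{y'})_{\ge1}$. After truncation to degrees $0,\ldots,n-1$ we have $\hom(\Omega,M_{y'})\ge2>\hom(e_0B,M_{y'})$. So there is a non-split extension of $M_y$ by $M_{y'}$.

($\Rightarrow$) Write $M=M_y$ and $M'=M_{y'}$, and use primes for the data attached to $M'$. By symmetry we may assume that there is a non-split sequence $0\to M'\to P\to M\to0$. The structure maps of $P$ are triangular, with diagonal entries $\phi_i$ and $\phi_i'$ and off-diagonal entry $\gamma_i\in V_i^*$. The extension $0\to F_i'\to F_i(P)\to F_i\to0$ has class $\varepsilon_i=\iota'\gamma_i\pi$. By naturality of $w_P$,
\begin{equation}\label{eq.natural}
\varepsilon_{i+1}w_M\;=\;w_{M'}\varepsilon_i\qquad\text{for all }w\in W_i.
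\end{equation}

We first show that $\varepsilon_1\ne0$. The map $\gamma\mapsto\iota'\gamma\pi$ is dual to the map $\Hom(F_i',F_i)\to V_i$, $f\mapsto\pi f\iota'$. The latter is injective: an $f$ in its kernel is a morphism of extensions, and $\phi_i$ and $\phi_i'$ are linearly independent. The bundles $F_i$ and $F_i'$ differ in exactly two summands, of different classes, so $\hom(F_i',F_i)=n-2$. Hence the kernel of $\gamma\mapsto\iota'\gamma\pi$ is spanned by $\phi_i$ and $\phi_i'$.

Suppose all the $\varepsilon_i$ vanish, and write $\gamma_i=\alpha_i\phi_i+\beta_i\phi_i'$. Since $P$ is a module, $\phi_i\otimes\gamma_{i+1}+\gamma_i\otimes\phi'_{i+1}$ vanishes on the relations, and hence so does $(\alpha_i+\beta_{i+1})\phi_i\otimes\phi'_{i+1}$. But $\hom(F_i,F'_{i+1})=n-2$, so $\beta_{i+1}=-\alpha_i$ by \eqref{eq.thin}. A triangular change of bases then makes every $\gamma_i$ zero, which is a contradiction. So some $\varepsilon_i$ is non-zero. Since $w_M$ and $w_{M'}$ are isomorphisms for general $w$, \eqref{eq.natural} shows that $\varepsilon_1\ne0$.

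By \eqref{eq.natural}, the image of the map $W_1\to\Ext^1(F_1,F_2')$, $w\mapsto w_{M'}\varepsilon_1$, is a non-zero $\End(F_2')$-$\End(F_1)$-bimodule. The simple modules over these two algebras have dimension one, so this bimodule has a one-dimensional quotient. We obtain a hyperplane $I\subseteq W_1$ that is both a right submodule of $\Hom(F_1,F_2)$ and a left submodule of $\Hom(F_1',F_2')$.

The one-sided submodules of codimension one in $W_1=\Hom(F_1,F_2)\cong\End(F_1)$ are the maximal ideals $I_0,\ldots,I_g$, where $I_a$ is the kernel of the projection onto $\End(G_a)$. We now identify them. Let $F^{+a}$ be obtained from $F_1$ by replacing $y_a$ with $y_a+q$. The construction in Lemma~\ref{lem.My}(2) does not use flatness. Applied to the frame $(L_i,\xi_{i+1})$, it gives a non-zero $\phi\in\Ext^1(\xi_2,L_1)=W_1^*$ with middle term $F^{+a}$. The map $\Hom(F_1,F^{+a})\to\Hom(F_1,\xi_2)=W_1$ is injective, and its image is a right submodule contained in $\ker\phi$. Since $y$ is separated, $\hom(G_b,F^{+a})$ equals $\hom(G_b,F_1)$ when $b\ne a$ and is one less when $b=a$. So this image is $I_a$, and $I_a=\ker\phi$.

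The same applies to $M'$. The extension defined by $I$ therefore has middle term $F^{+a}\cong(F')^{+b}$ for some $a$ and $b$. Comparing the determinants of the parts with the slope of $\sfw_c$ gives $t\in\{0,\pm q\}$.
\end{proof}

\subsection{The polarized variety $(Y,H)$}

Assume $k\ne n-1$. Let $c_1<\cdots<c_s$ be the indices with $n_c\ge3$, and put $d_j=n_{c_j}-2$. The orbits of $\Sigma$ on $\{0,\ldots,g\}$ are $s+1$ intervals, of sizes $m_0,\ldots,m_s$ say. The sequence $(m_0,d_1,m_1,\ldots,d_s,m_s)$ determines $(n_1,\ldots,n_g)$. In terms of effective divisors on $X$,
$$
Y\;=\;\Big\{(D_0,\ldots,D_s)\in S^{m_0}X\times\cdots\times S^{m_s}X\;\Big|\;\sum_j\Sum(D_j)=\delta(L_0)+\delta(\xi_0)\Big\}.
$$
The functions $\beta_j=\Sum(D_0+\cdots+D_{j-1})$ define a smooth morphism $\beta:Y\to X^s$ whose fibers are products of projective spaces. So $\beta$ is the Albanese map. Numerically,
\begin{equation}\label{eq.H}
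H\;=\;\sum_{j=0}^s\Theta_j\,+\,\sum_{j=1}^sd_j\,\beta_j^*(0),
\end{equation}
where $\Theta_j=\{0\in D_j\}$ is the pullback of an ample divisor on $S^{m_j}X$.

For $a<b$, a \textsf{root curve of type $(a,b)$} is a curve in $Y$ along which one point of $D_a$ moves by $t\in X$, one point of $D_b$ moves by $-t$, and all other points are fixed. It is \textsf{simple} if $b=a+1$. The simple root curves are the images of the maps $t\mapsto y+t\epsilon_c$ with $n_c\ge3$.

\begin{proposition}\label{prop.roots}
Let $(Y^\dagger,H^\dagger)$ be obtained in the same way from a frame of type $(n,k^\dagger)$, $k^\dagger\ne n-1$, on an elliptic curve $X^\dagger$. If $f:Y\to Y^\dagger$ is an isomorphism and $f^*H^\dagger$ is numerically equivalent to $H$, then $k^\dagger\in\{k,k'\}$ and $f$ sends simple root curves to simple root curves.
\end{proposition}
\begin{proof}
For an elliptic subgroup $B\subseteq X^s$, let $J(B)$ be the set of coordinates that are non-constant on $B$. Let $\lambda(B)$ be the least degree $H\cdot C$ of an irreducible curve $C$ such that $\beta(C)$ is a translate of $B$. We claim that every such $C$ satisfies
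\begin{equation}\label{eq.degree}
H\cdot C\;\ge\;2+\sum_{j\in J(B)}d_j,
\end{equation}
with equality exactly for the root curves.

Put $a=\min J(B)-1$ and $b=\max J(B)$. Both $D_a$ and $D_b$ vary along $C$, so \eqref{eq.degree} follows from \eqref{eq.H}. Root curves give equality. Conversely, suppose equality holds. Then the other $D_j$ are constant, $\Theta_a\cdot C=\Theta_b\cdot C=1$, and $\Sum(D_a)$ is an isomorphism from the normalization $\widetilde C$ to $X$. The universal divisor $D_a\subseteq\widetilde C\times X$ has degree one over $X$, so it is the sum of a constant divisor and the graph of a non-constant map $\varphi:X\to\widetilde C$. Up to a translation, $\Sum(D_a)\circ\varphi$ is multiplication by $\deg\varphi$. Comparing degrees gives $\deg\varphi=1$. The same holds for $D_b$, so $C$ is a root curve. This proves the claim.

The $j^{\rm th}$ coordinate axis of $X^s$ has $\lambda=2+d_j$, and every other $B$ with $j\in J(B)$ has larger $\lambda$. So the axes are exactly those $B$ that do not lie in the sum of the subgroups with smaller $\lambda$. The isomorphism of Albanese varieties induced by $f$ preserves $\lambda$. It therefore matches the axes, the numbers $d_j$, and the sets $J(B)$. By the claim, $f$ sends root curves to root curves.

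A root curve of type $(a,b)$ has $J(B)=\{a+1,\ldots,b\}$. So the bijection between the axes preserves intervals, and it is either the identity or the reversal. After reversing the numbering for $Y^\dagger$ if necessary, $f$ preserves the types of root curves. There are $m_am_b$ root curves of type $(a,b)$ through a general point of $Y$. If $s\ge2$, these products determine all the $m_a$. If $s=1$, then $m_0m_1$ and $m_0+m_1=1+\dim Y$ determine $\{m_0,m_1\}$. Hence the two continued fractions agree up to reversal.
\end{proof}

\section{Central elements and reduction modulo a prime}
\label{sect.center}

\subsection{Periodic frames}

In this subsection $\Bbbk$ is any algebraically closed field, and $Nq=0$ for some $N\ge1$. We choose all frames so that $L_{i+N}=L_i$ and $\xi_{i+N}=\xi_i$, and we choose the maps between frames periodically too. Then $A_{i+N,j+N}=A_{ij}$.

\begin{definition}
An $N$-periodic sequence $z$ of elements $z_i\in A_{i,i+N}$ is a \textsf{special element} if, for each $i$, there are $w_l\in W_l$, $i\le l<i+N$, with the following property: for every module $P$, the composition $\mathbf w:F_i(P)\to F_{i+N}(P)$ of the maps $(w_l)_P$ satisfies
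\begin{equation}\label{eq.special}
\mathbf w\iota\;=\;\iota\,(z_i\otimes1)\qquad\text{and}\qquad\pi\mathbf w\;=\;(z_{i-1}\otimes1)\,\pi.
\end{equation}
\end{definition}

Condition \eqref{eq.special} says that $\mathbf w$ is a morphism of extensions. Comparing the extension classes gives
\begin{equation}\label{eq.central}
z_{i-1}v\;=\;vz_i\qquad\text{for all }v\in V_i=V_{i+N}.
\end{equation}
In this sense special elements are central. Their advantage is that they remain central in a larger algebra.

\begin{lemma}\label{lem.special}
If $n=1$, there is a special element with every $z_i\ne0$. If $n\ge2$, the homomorphism $A'\to A$ attached to a subframe sends special elements to special elements.
\end{lemma}
\begin{proof}
Let $n=1$, let $M$ be the periodic module in \S\ref{sssect.one}, and let $z_i$ act as the identity $M_i\to M_{i+N}$. For non-zero $w_l$, the map $\mathbf w$ is an automorphism of the stable bundle $F_i(M)=F_{i+N}(M)$, so we can scale it to be the identity. Then \eqref{eq.special} holds for $M$. By exactness of the functors $F_i$, it holds for the submodules $e_jA$ of $M$, and hence for all modules.

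Let $n\ge2$ and let $P$ be an $A$-module. By the proof of Lemma~\ref{lem.sub}(1), the inclusions $F_i(P)\subseteq F_i'(P)$ are isomorphisms away from $p$, and they are compatible with $\iota$, $\pi$, and the maps $w_P$ for $w\in W_i'$. So \eqref{eq.special} for $A'$ implies \eqref{eq.special} for $A$.
\end{proof}

For $y\in\wY$, let $O(y)$ be the finite set $\{y'\in\wY\mid y_a'-y_a\in\ZZ q\text{ for all }a\}$.

\begin{proposition}\label{prop.block}
Assume the frame is flat.
\begin{enumerate}
\item There are finitely many special elements that generate an ideal containing $A_{ij}$ for all $j-i\gg0$.
\item Suppose $n\ge2$, and let $y\in\wY$ satisfy $y_a-y_b\notin\ZZ q$ for all $a\ne b$. The set in \textup{(1)} can be chosen in the form $\bfz\cup\{z_\infty\}$ so that
\begin{enumerate}
\item for every $y'\in O(y)$, $\bfz$ annihilates $M_{y'}$ and $z_\infty$ acts bijectively on it;
\item every finitely generated module annihilated by $\bfz$ has a finite filtration whose factors are subquotients of the modules $M_{y'}$, $y'\in O(y)$.
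\end{enumerate}
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $n$. The case $n=1$ is Lemma~\ref{lem.special}. For $n\ge2$ it suffices to find special elements satisfying (a) and (b), since these imply that each $e_iA/(\bfz,z_\infty)$ is finite dimensional.

A \textsf{tower} is a sequence of frames that starts with $(L,\xi)$ and in which each frame is a subframe of the one before. The classes in a tower are forced, while each frame after the first can be chosen freely in a family parametrized by $X$. A tower gives a homomorphism from the algebra of its last frame to $A$, and this homomorphism preserves special elements. We need two observations.

First, each class $\sfw_a$ with $a<g$ occurs in a tower. Indeed, $\sfw_a$ is the class of a subframe of $(L^{(a)},\xi)$. By induction on $a$, it is enough to see that the class of a subframe of a quotient frame occurs in a tower. In normal form that class is $(1,d)$ with $d=\lfloor n/k\rfloor$, and a tower begins with the classes $(1,0),(1,1),\ldots,(1,d)$.

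Second, if $\cE$ is a stable bundle of slope $>1$, then $\Hom(L_i,\cE)=\sum_{p\in X}\Hom(L_i(p),\cE)$. Indeed, $L_i^{-1}\otimes\cE$ is globally generated, so a functional vanishing on the right-hand side defines a map $\cE\to L_i$, which must be zero. Applying this repeatedly has two consequences. If the last frame $(G,\xi)$ of a tower is fixed and the intermediate frames vary, the compositions $L_i\to G_i$ span $\Hom(L_i,G_i)$. If the last frame has dimension one and is also allowed to vary, the resulting lines in $V_i$ span $V_i$.

Fix $a<g$. Let $G_{a,i}$ be the stable bundle of class $\sfw_a$ with $\delta=y_a-iq$, and let $B_a$ be the algebra of the frame $(G_{a,i},\xi_i)$. This is a subframe of $(L^{(a)}(y'),\xi)$ for every $y'\in O(y)$. The cone of $L_i^{(a)}(y')\to L_i$ is an iterated extension of the $G_b(y')$ with $b<a$, and the hypothesis on $y$ gives $\Ext^1(G_b(y'),G_{a,i})=0$. Hence $\Hom(L_i,G_{a,i})$ maps onto the one-dimensional space $\Hom(L_i^{(a)}(y'),G_{a,i})$. By the two observations, the composition
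$$
L_i^{(a)}(y')\;\to\;L_i\;\to\;G_{a,i}
$$
is non-zero for a dense open set of the towers ending in $(G_{a,i},\xi_i)$. Only finitely many pairs $(y',i\bmod N)$ occur, so one tower works for all of them. It gives a homomorphism $B_a\to A$ whose composition with each $A\to A^{(a)}(y')$ is, up to scalars, the one in Lemma~\ref{lem.sub}(1). Apply (1) to each $B_a$, and let $\bfz$ consist of the images in $A$ of the special elements so obtained.

Similarly, there is a tower ending in dimension one whose lines in the $V_i$ act non-trivially on every $M_{y'}$. Let $z_\infty$ be the image of the special element given by Lemma~\ref{lem.special}. It acts bijectively on every $M_{y'}$.

Among any $N$ consecutive integers there is an $l$ with $G_{a,l}\cong G_a(y')$. For this $l$, the space $(B_a)_{l-1,l}$ maps to zero in $A^{(a+1)}(y')$. So $\bfz$ annihilates $M_{y'}$. This proves (a).

For (b), let $mA$ be a cyclic $A^{(a)}(y')$-module that is annihilated by $\bfz$, where $m$ has degree $j$. Its submodules $m(B_a)_{jl}A$ decrease with $l$ and vanish for $l\gg0$. The $l^{\rm th}$ factor is generated by finitely many elements that are annihilated by $(B_a)_{l,l+1}$. By Lemma~\ref{lem.sub}, it is a module over the algebra of the quotient frame with cone $G_{a,l+1}$. That algebra is $A^{(a+1)}(y'')$ for some $y''\in O(y)$. Repeating this for $a=0,\ldots,g-1$, we reach cyclic modules over the algebras $A^{(g)}(y')$. These are subquotients of the $M_{y'}$.
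\end{proof}

\subsection{Reduction modulo a prime}
\label{ssect.reduction}

Let $Q=Q_{n,k}(E,\tau)$ with $\tau\notin E[n]$. The data $(X,q,\cU,\cN)$ in Proposition~\ref{prop.compare} are defined over a finitely generated ring $R\subseteq\CC$, which we are free to enlarge. We may assume that in every fiber $X$ is an elliptic curve, $q\ne0$, and $\cU$ is stable. Formula \eqref{eq.residue} then defines a graded $R$-algebra $Q_R$, compatibly with base change.

Let $\mathfrak m$ be a maximal ideal of $R$, and let $\Bbbk$ be an algebraic closure of the finite field $R/\mathfrak m$. We call $\overline Q=Q_R\otimes_R\Bbbk$ a \textsf{reduction} of $Q$. Since $\dim\overline Q_d\ge\dim Q_d$, Proposition~\ref{prop.flat} and Corollary~\ref{cor.flat} show that the frame of $\overline Q$ is flat and that each $(Q_R)_d$ is projective.

Over $\Bbbk$, both $q$ and $\cN$ have finite order, so $\Phi^N\cong\operatorname{id}$ for some $N\ge1$. We use such an isomorphism to make the frame $N$-periodic. The identifications $A_{i+N,j+N}=A_{ij}$ are then those given by $A_{ij}=\overline Q_{j-i}$.

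\begin{proposition}\label{prop.regular}
Every $Q_{n,k}(E,\tau)$, and every reduction $\overline Q$, is a noetherian Koszul Artin-Schelter regular algebra with Hilbert series $(1-t)^{-n}$.
\end{proposition}
\begin{proof}
If $\tau\in E[n]$, then $Q$ is a twist of a polynomial ring and the result follows from \cite{Zh}. Assume $\tau\notin E[n]$. We already know the Hilbert series and the Koszul property.

By \eqref{eq.central}, the terms $z_i\in\overline Q_N$ of the special elements commute with one another, and the symmetric functions of $z_0,\ldots,z_{N-1}$ are central in $\overline Q$. By Proposition~\ref{prop.block}(1), $\overline Q$ is therefore a finite module over a finitely generated central subalgebra. So $\overline Q$ is noetherian, and each $\Ext^j(\Bbbk,\overline Q)$ is finite dimensional.

Let $d$ be the least $j$ for which this group is non-zero. Since the global dimension is $n$, the cohomology of $\Bbbk\otimes^{\rm L}\RHom(\Bbbk,\overline Q)$ in degree $d-n$ is $\Tor_n(\Bbbk,\Ext^d(\Bbbk,\overline Q))$. This is non-zero because $\Tor_n(\Bbbk,-)$ is left exact. But $\RHom(\Bbbk,\overline Q)$ is a complex of free modules in degrees $0,\ldots,n$. Hence $d=n$, and the Hilbert series shows that $\Ext^n(\Bbbk,\overline Q)\cong\Bbbk(n)$. The same argument works on the other side, so $\overline Q$ is regular.

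The minimal resolution of the trivial module lifts from $R/\mathfrak m$ to $R_{\mathfrak m}$, so $Q$ is regular by semicontinuity. Finally, let $\mathfrak o$ be a valuation ring of $\CC$ dominating $R_{\mathfrak m}$, with residue field $\mathbb K$. The map $I\mapsto(I\cap Q_{\mathfrak o})\otimes\mathbb K$ sends graded one-sided ideals of $Q$ to those of $Q_{\mathbb K}$, and it preserves inclusions and Hilbert series. Like $\overline Q$, the algebra $Q_{\mathbb K}$ is finite over a finitely generated central subalgebra. Hence $Q$ is noetherian.
\end{proof}

\section{Derived equivalences}
\label{sect.derived}

\subsection{Preliminaries}

Let $Q$ be one of the algebras in Proposition~\ref{prop.regular}, and let $\cO$ be the image of $Q$ in $\qgr(Q)$. We use three standard facts.
\begin{enumerate}
\item $\RHom(\cO,\cO(m))=Q_m$ for $m>-n$ \cite[Thm.~8.1]{AZ}.
\item If $\cG=\bigoplus_{i=0}^{n-1}\cO(-i)$, then $\RHom(\cG,-)$ is an equivalence from $\sfD(Q)$ to the bounded derived category of finite dimensional $\nabla$-modules \cite{MM}.
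\item The Serre functor is $\omega[n-1]$, where $\omega$ is the degree shift $(-n)$ followed by twisting the action by a graded automorphism $\nu$ of $Q$ \cite[Appendix~A]{dNV}.
\end{enumerate}
Hilbert polynomials identify $K_0(\sfD(Q))$ with the group of integer-valued polynomials of degree $<n$. In particular, $\sfD(Q)$ determines $n$, and every equivalence commutes with $\omega$. The classes fixed by $\omega$ are the constant polynomials.

By Lemma~\ref{lem.My}(1), $\Tor_*((M_y)_{\ge i},\Bbbk)$ lies in degrees $\le i+n$. Letting $i\to-\infty$ gives $M_y\otimes^{\rm L}\Bbbk=0$. By regularity, $\RHom_{\Gr}(\Bbbk(j),M_y)=0$ for all $j$. Hence, for every bounded complex $\cT$ of finitely generated free modules,
\begin{equation}\label{eq.saturated}
\RHom_{\qgr}(\cT,M_y)\;=\;\Hom_{\Gr}(\cT,M_y).
\end{equation}
In particular, the equivalence in (2) sends $M_y$ to its truncation.

\subsection{General points go to points}

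\begin{proposition}\label{prop.points}
Let $Q=Q_{n,k}(E,\tau)$ be non-degenerate, and let $Q^\dagger$ be either a non-degenerate elliptic algebra or a polynomial ring. Let $\Psi:\sfD(Q)\to\sfD(Q^\dagger)$ be an equivalence. After composing $\Psi$ with a shift, $\RHom(\cG^\dagger,\Psi M_y)$ is a point for all $y$ in a dense open subset of $\wY$.
\end{proposition}
\begin{proof}
Represent $\Psi^{-1}\cG^\dagger$ by a bounded complex $\cT$ of finite sums of the modules $Q(-i)$, $0\le i<n$. It suffices to show that, for general $y$, the complex $\Hom_{\Gr}(\cT,M_y)$ has cohomology in a single degree. Indeed, $\Psi M_y$ has Hilbert polynomial $\pm1$, so that cohomology is then a $\nabla^\dagger$-module whose components have dimension one. It is indecomposable, so it is a point.

We first pass to a reduction. The complex $\cT$ is a tilting complex for $\nabla$, with endomorphism algebra $\nabla^\dagger$. Choose $R$ as in \S\ref{ssect.reduction} for both algebras, large enough that this statement holds over $R$ and that the universal families in \S\ref{ssect.My} are defined over $R$. The complexes $\Hom_{\Gr}(\cT,M_y)$ are then the fibers of a complex of vector bundles on the integral scheme $\wY_R$. By semicontinuity, it is enough to find one $\Bbbk$-point $y$ at which the cohomology lies in a single degree.

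The reduction $\overline\cT$ is a tilting complex. By Rickard's theorem \cite{Ric}, there is an equivalence $\sfD(\overline Q)\to\sfD(\overline Q{}^\dagger)$ sending it to $\cG^\dagger$. Therefore $\Hom(\overline\cT,\omega^{-t}\overline\cT[j])=0$ for $t\ge0$ and $j\ne0$. The automorphism $\nu$ of $\overline Q$ is defined over a finite field, so it has finite order. Hence, by (1),
\begin{equation}\label{eq.vanish}
H^j\Hom_{\Gr}(\overline\cT,\overline\cT(m))\;=\;0\qquad\text{for $j\ne0$ and all sufficiently divisible $m>0$.}
\end{equation}

Let $U\subseteq\wY_\Bbbk$ be a dense open set on which the dimensions of the cohomology groups of $\Hom_{\Gr}(\overline\cT,M_y)$ are constant. Choose $y$ as in Proposition~\ref{prop.block}(2) with $O(y)\subseteq U$, and let $\bfz$ and $z_\infty$ be as in that proposition. The graded modules on which $z_\infty$ acts bijectively form the module category of the algebra
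$$
\cA\;:=\;\End_{\Gr}\Big(\bigoplus_{i=0}^{N-1}\overline Q(-i)[z_\infty^{-1}]\Big).
$$
This algebra is finite over the central subalgebra generated by the $z/z_\infty$, $z\in\bfz$. Its completion $\widehat\cA$ at the ideal generated by these elements is therefore semiperfect. By Proposition~\ref{prop.block}(2), the simple $\widehat\cA$-modules are exactly the $M_{y'}$ with $y'\in O(y)$.

Localizing and completing $\overline\cT$ gives a bounded complex of finitely generated projective $\widehat\cA$-modules. Let $\widehat\cT$ be the minimal complex homotopy equivalent to it. Localization is a direct limit over the shifts by multiples of $N$, and completion is flat. So \eqref{eq.vanish} gives $\Hom(\widehat\cT,\widehat\cT[j])=0$ for $j\ne0$.

The multiplicity of the projective cover of $M_{y'}$ in $\widehat\cT^{-j}$ is $\dim H^j\Hom_{\Gr}(\overline\cT,M_{y'})$. This does not depend on $y'$, because $O(y)\subseteq U$. Thus every non-zero term of $\widehat\cT$ contains every indecomposable projective. Let $\widehat\cT^a$ and $\widehat\cT^b$ be the first and last non-zero terms. The identity of a common summand defines a chain map $\widehat\cT\to\widehat\cT[b-a]$. It is not null-homotopic, because the differentials have their images in the radical. Hence $a=b$, as required.
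\end{proof}

\subsection{The polarization is preserved}

\begin{proposition}\label{prop.polar}
Let $Q$ and $Q^\dagger$ be non-degenerate, and let $\Psi:\sfD(Q)\to\sfD(Q^\dagger)$ be an equivalence. After composing $\Psi$ with a shift, there is an isomorphism $f:Y\to Y^\dagger$ such that $\Psi M_y\cong M^\dagger_{f(y)}$ for general $y$, and $f^*H^\dagger$ is numerically equivalent to $H$.
\end{proposition}
\begin{proof}
Proposition~\ref{prop.points} gives an injective morphism from a dense open subset of $Y^\circ$ to $\Gamma^\dagger$. By Proposition~\ref{prop.largest}, $g\le g^\dagger$, and so $g=g^\dagger$ by symmetry. The same proposition now shows that general points land in the image of $(Y^\dagger)^\circ$. As the characteristic is zero, we obtain a birational map $f:Y\dashrightarrow Y^\dagger$ with $\Psi M_y\cong M^\dagger_{f(y)}$ on a dense open set $U$.

Let $C$ be a smooth projective curve with a map to $\wY$ whose image in $Y$ meets $U$. Let $d$ and $d^\dagger$ be the degrees of $H$ and $H^\dagger$ on $C$, the latter computed from the extension of $C\dashrightarrow Y^\dagger$ to a morphism. We claim that $d^\dagger\le d$.

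By Lemma~\ref{lem.My}(3), the $M_y$ form a family $\cM=(\cM_i)$ of line bundles on $C$ with $\deg\cM_i=id$. The functor $\Hom_{\Gr}(-,\cM)$ on bounded complexes of free modules annihilates the resolution of every $\CC(j)$. It therefore induces a functor $\sfD(Q)\to\sfD^b(C)$. Let $\cK_i$ be its value at $\Psi^{-1}\cO^\dagger(-i)$, and let $\cJ_i$ be the zeroth cohomology sheaf of $\cK_i$ modulo torsion. By \eqref{eq.saturated}, the fiber of $\cK_i$ over $y\in U$ is $(M^\dagger_{f(y)})_i$. So $\cJ_i$ is a line bundle, and over $U$ the map $\cJ_{i-1}\otimes V_i^\dagger\to\cJ_i$ defines the morphism $\phi_i^\dagger\circ f$. It follows that $\deg\cJ_i-\deg\cJ_{i-1}\ge d^\dagger$, whence
$$
\deg\cJ_{nt}\;\ge\;\deg\cJ_0+ntd^\dagger\qquad\text{for all }t\ge0.
$$

On the other hand, $\Psi^{-1}\cO^\dagger(-nt)\cong\omega^t\Psi^{-1}\cO^\dagger$. So $\cK_{nt}$ is represented by a complex whose terms have ranks independent of $t$ and are sums of line bundles of degree $ntd+O(1)$. Let $\mathcal Z\supseteq\mathcal B$ be its sheaves of cycles and boundaries in degree zero. Since $\mathcal Z$ is a subsheaf of such a sum, $\deg\mathcal Z\le ntd\rank\mathcal Z+O(1)$. Since $\mathcal B$ is a quotient of such a sum, $\deg\mathcal B\ge ntd\rank\mathcal B-O(1)$. Hence $\deg\cJ_{nt}\le ntd+O(1)$. Letting $t\to\infty$ proves the claim.

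Every curve in $Y$ or $Y^\dagger$ has a finite cover that lifts to $\wY$ or $\wY^\dagger$, and the claim applies to $\Psi^{-1}$ as well. So, on a smooth projective variety $Z$ resolving $f$, the pullbacks of $H$ and $H^\dagger$ have the same degree on every curve that meets a certain dense open set. These curves include the general complete intersections of very ample divisors. By the Hodge index theorem, the two pullbacks are numerically equivalent. As $H$ and $H^\dagger$ are ample, the maps $Z\to Y$ and $Z\to Y^\dagger$ contract the same curves. Both $Y$ and $Y^\dagger$ are smooth, so $f$ is an isomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}

$(5)\Rightarrow(1)$. We use (I)--(III) in \S\ref{ssect.known}. If both algebras are degenerate, their spaces of relations are obtained from that of the polynomial ring by applying $1\otimes\sigma$ and $1\otimes\sigma^\dagger$ for some $\sigma,\sigma^\dagger\in H_n$. So $Q^\dagger$ is the twist of $Q$ by $\sigma^\dagger\sigma^{-1}$. Otherwise $\tau^\dagger=\mu(\tau+\zeta)$ for some $\zeta\in E[n]$, and $Q^\dagger\cong Q_{n,k}(E,\tau+\zeta)=Q^\sigma$.

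$(1)\Rightarrow(2)$ is a general property of twists \cite{Zh}. $(2)\Rightarrow(3)$ holds because an equivalence preserves the noetherian objects and the objects of finite length. $(3)\Rightarrow(4)$ is clear.

$(4)\Rightarrow(5)$. We have seen that $n=n^\dagger$. We may assume that $Q$ is non-degenerate, so that $n_c\ge3$ for some $c$. Let $y\in\wY$ be general and put $y'=y+q\epsilon_c$. By Proposition~\ref{prop.ext}, $M_y$ and $M_{y'}$ are non-isomorphic objects of $\sfD(Q)$ with a non-zero $\Ext^1$ between them.

Suppose $Q^\dagger$ is degenerate. We may replace it by a polynomial ring. By Proposition~\ref{prop.points}, some equivalence sends $M_y$ and $M_{y'}$ to the structure sheaves of two distinct points of $\PP^{n-1}$. This is impossible, since there are no extensions between those sheaves.

So $Q^\dagger$ is non-degenerate. Let $f$ be as in Proposition~\ref{prop.polar}. By Proposition~\ref{prop.roots}, $k^\dagger\in\{k,k'\}$ and $f$ maps the simple root curve $t\mapsto y+t\epsilon_c$ isomorphically onto a simple root curve. Thus there are $y^\dagger\in\wY^\dagger$, an index $c^\dagger$ with $n^\dagger_{c^\dagger}\ge3$, and an isomorphism of elliptic curves $\mu:X\to X^\dagger$ such that
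$$
f(y+t\epsilon_c)\;=\;y^\dagger+\mu(t)\epsilon_{c^\dagger}\qquad\text{in $Y^\dagger$, for all $t\in X$.}
$$
Since $y$ is general, $f(y)$ and $f(y')$ are separated, and the equivalence sends $M_y$ and $M_{y'}$ to $M^\dagger_{f(y)}$ and $M^\dagger_{f(y')}$. Proposition~\ref{prop.ext}, applied to $Q^\dagger$, gives $\mu(q)=\pm q^\dagger$. After replacing $\mu$ by $-\mu$ if necessary,
$$
(E,n\tau)\;\cong\;(X,q)\;\cong\;(X^\dagger,q^\dagger)\;\cong\;(E^\dagger,n\tau^\dagger).
$$
This completes the proof. \qed

\subsection{An equivalence that does not come from a twist}
\label{ssect.spherical}

The next result shows that the word ``general'' cannot be removed from Proposition~\ref{prop.polar} by replacing $Y$ with the set of all points, and that an equivalence $\sfD(Q)\to\sfD(Q^\dagger)$ need not respect the abelian categories.

\begin{proposition}
If $Q=Q_{4,1}(E,\tau)$ and $\tau\notin E[4]$, then $\sfD(Q)$ has an autoequivalence that sends $\cO$ to a complex with cohomology in two different degrees.
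\end{proposition}
\begin{proof}
In normal form, $L_i\otimes\xi_i$ is a line bundle of degree $4$ that does not depend on $i$. Let $G$ be a square root of it. The pencil $\Hom(L_i,G)$ gives a non-split sequence $0\to L_i\to G^{\oplus2}\to\xi_i\to0$. By \eqref{eq.thin}, the classes $\phi_i$ of these sequences define a module $M$, and its image in $\qgr(Q)$ is simple.

A self-extension of $M$ in $\qgr(Q)$ comes from a self-extension of some $M_{\ge j}$. Define $\gamma_i$ and $\varepsilon_i=\iota\gamma_i\pi$ as in the proof of Proposition~\ref{prop.ext}. Now $\varepsilon_i\in\Ext^1(G^{\oplus2},G^{\oplus2})$ is a $2\times2$ matrix, and its trace is zero because $\pi\iota=0$. By \eqref{eq.natural}, $\varepsilon_{i+1}w=w\varepsilon_i$ for every $2\times2$ matrix $w$. So $\varepsilon_i$ is a scalar, and hence zero. The map $f\mapsto\pi f\iota$ on $\End(G^{\oplus2})$ annihilates only the scalars, so the kernel of the dual map $\gamma\mapsto\iota\gamma\pi$ is $\CC\phi_i$. Thus $\gamma_i\in\CC\phi_i$, and a change of bases splits the extension. Hence $\Ext^1(M,M)=0$.

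The Euler form on $K_0(\sfD(Q))$ is that of $\PP^3$, so
$$
0\;=\;\chi(M,M)\;=\;1+\ext^2(M,M)-\hom(M,\omega M).
$$
Since $M$ and $\omega M$ are simple, $\Ext^2(M,M)=0$ and $\omega M\cong M$. So $M$ is a $3$-spherical object, and the twist in $M$ is an autoequivalence \cite{ST}. It sends $M$ to $M[-2]$. It sends $\cO$ to the cone of a map $M[-3]\to\cO$, which has cohomology $\cO$ in degree $0$ and $M$ in degree $2$.
\end{proof}

\end{document}
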